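\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Div}{div}
\newcommand\CC{\mathbb C}
\newcommand\HH{\mathbb H}
\newcommand\PP{\mathbb P}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\fa{\mathfrak a}

\begin{document}

\title{Recognizing symmetric spaces among negative quaternion-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact quaternion-K\"ahler manifold of negative scalar curvature. We prove that either $M$ is locally symmetric, or all its proper quaternionic submanifolds, including arbitrarily small germs, lie in finitely many compact proper ones. It follows that the closure of a complete quaternionic submanifold is always a compact quaternionic submanifold. Nothing is assumed about sectional curvature, codimension or the fundamental group. We also prove that $M$ is locally symmetric as soon as a positive power of the contact line bundle has a nonzero section near a single twistor line. Both proofs apply a Bochner formula to a Wronskian.
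\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $M$ of dimension $4n\ge 8$ is \emph{quaternion-K\"ahler} if it carries a parallel subbundle $Q\subset \operatorname{End}(TM)$ which is locally spanned by orthogonal almost complex structures $I_1,I_2,I_3=I_1I_2$. For $n=1$ we use the same name for anti-self-dual Einstein manifolds. All these metrics are Einstein. If the scalar curvature is nonzero, the twistor space $\pi\colon Z\to M$ is a complex contact manifold \cite{Sal}, with contact sequence
\[
0\to F\to TZ\to L\to 0 .
\]

The motivating question of \cite{BW} is whether a compact quaternion-K\"ahler manifold of nonzero scalar curvature has to be locally symmetric. For positive scalar curvature this is the LeBrun--Salamon conjecture. Buczy\'nski and Wi\'sniewski proved it in dimensions $12$ and $16$. Proofs in all dimensions have now been given by OpenAI \cite{OAI} and by Hu, Liu and Wan \cite{HLW}, see also \cite{Fu}.

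This leaves the case of negative scalar curvature; we call such manifolds \emph{negative}. Here $Z$ is not Fano, and a compact $M$ has no Killing fields, so the methods of the positive case do not apply. Complete examples come in infinite dimensional families \cite{LeB}, whereas every known compact example is locally symmetric.

We do not decide whether other compact examples exist. We prove that very little, and purely local, information forces a compact negative manifold to be locally symmetric.

\subsection{Quaternionic submanifolds}

A submanifold is \emph{quaternionic} if its tangent spaces are preserved by $Q$. Our submanifolds are connected, immersed and of positive dimension. They need not be closed or complete.

\begin{thm}\label{thm_main}
Let $M$ be a compact negative quaternion-K\"ahler manifold. There is a finite set $\cS$ of compact quaternionic submanifolds of $M$ such that every quaternionic submanifold of $M$ is either an open part of a member of $\cS$, or is contained in a locally symmetric member of $\cS$.

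In particular, if $M$ is not locally symmetric, then all its proper quaternionic submanifolds lie in finitely many compact proper ones.
\end{thm}

For example, $M$ is locally symmetric if it has infinitely many maximal compact proper quaternionic submanifolds. The same holds if a single germ of a quaternionic submanifold of real codimension $4$ fails to extend to a compact one. In both cases $\pi_1(M)$ is then an arithmetic lattice, by \cite{Mar,Cor,GS}.

The theorem also extends the orbit closure theorems of Ratner and Shah \cite{Rat,Shah} to this setting of variable curvature.

\begin{thm}\label{thm_closure}
In a compact negative quaternion-K\"ahler manifold, the closure of a complete quaternionic submanifold $\Sigma$ is a compact quaternionic submanifold. If its dimension is larger than that of $\Sigma$, then it is locally symmetric.
\end{thm}

The closest earlier result is due to Filip, Fisher and Lowe \cite{FFL}. They show that a compact real analytic manifold of dimension at least $3$ and negative sectional curvature, with infinitely many closed totally geodesic hypersurfaces, is hyperbolic. It is then arithmetic by \cite{BFMS,MM}. We borrow from \cite{FFL} the idea of treating the tangent spaces of all such submanifolds as one compact analytic set. The rest of the argument is different: the group $Sp(1)$ takes the place of hyperbolic dynamics. This is why we can allow any codimension and sectional curvatures of both signs.

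\subsection{Local sections of the contact line bundle}

In \cite{BW} the symmetric spaces are recognized through the sections of $L$. In the negative case one local section of any positive power of $L$ is enough.

\begin{thm}\label{thm_sections}
Let $M$ be a compact negative quaternion-K\"ahler manifold of dimension $4n\ge4$. If for some $m\ge1$ the bundle $L^m$ has a nonzero holomorphic section on a connected neighbourhood of a twistor line, then $M$ is locally symmetric.
\end{thm}

Sections of $L$ itself correspond to Killing fields. For $n\ge2$ one could also approach this theorem by applying Corlette's vanishing theorem \cite{Cor} to the monodromy of the local sections. Our proof uses no harmonic maps and includes $n=1$.

Together, the theorems show that the standard local constructions cannot be part of a compact example, even after increasing the dimension.

\begin{cor}\label{cor_nogo}
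Let $\Sigma$ be a negative quaternion-K\"ahler manifold, possibly incomplete, which is not locally symmetric. Suppose that
\begin{itemize}
\item $\Sigma$ has a nonzero Killing field, or
\item $\Sigma$ is open in a quaternion-K\"ahler quotient \cite{GL} of a quaternionic space form, of any signature, by a compact group acting locally freely on the zero set of the moment map.
\end{itemize}
Then $\Sigma$ is not isomorphic to a quaternionic submanifold, open or not, of any compact quaternion-K\"ahler manifold.
\end{cor}

\subsection{Plan of the paper and idea of the proofs}

Section~\ref{sec_curv} collects curvature identities and a Bochner formula.

In Section~\ref{sec_fam} we arrange all quaternionic submanifolds into finitely many foliated manifolds of finite volume. The Jacobi fields of such a family have a Wronskian, and its top $Sp(1)$-component solves a twistor equation. Integration shows that the Wronskian is $Sp(1)$-invariant. In Section~\ref{sec_sym} we deduce that a nontrivial family sweeps out a larger quaternionic submanifold, which is locally symmetric. For this we regard $\nabla R$ as a quintic form, and show that the secants of its set of triple points fill the space.

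Section~\ref{sec_sec} treats the Wronskian of the sections of $L^m$. The statements above are proved in Section~\ref{sec_proofs}.

\subsection{Notation}
\begin{itemize}
\item $M$ is a compact connected quaternion-K\"ahler manifold of dimension $4n$, scaled to have scalar curvature $-16n(n+2)$. Being Einstein, it is real analytic.
\item $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, $\Delta=\operatorname{tr}\nabla^2$, and $I_0=\operatorname{Id}$.
\item Locally $T_\CC M=E\otimes H$, where $E$ and $H$ come from the standard representations of $Sp(n)$ and $Sp(1)$. The symplectic form of $H$ is $\epsilon$.
\item For a quaternionic subspace $P\subset T_xM$ we write $P_\CC=E_P\otimes H$.
\end{itemize}

\section{Curvature and the action of $Sp(1)$}\label{sec_curv}

\subsection{Curvature identities}
We recall from \cite[\S3]{Sal} and \cite[Ch.~14]{Besse} that $R=R_0+W$. Here $R_0$ is the curvature tensor of the quaternionic hyperbolic space, and it is parallel. For a section $\psi$ of $S^4E^*$ we have
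\[
W(e_1\otimes h_1,\dots,e_4\otimes h_4)=\psi(e_1,\dots,e_4)\,\epsilon(h_1,h_2)\,\epsilon(h_3,h_4).
\]
In particular $R$ is invariant under $Sp(1)$ at every point. Moreover,
\[
R(X,Y)=R'(X,Y)+2\sum_{\alpha=1}^3\langle I_\alpha X,Y\rangle I_\alpha ,
\]
where $R'(X,Y)$ commutes with $Q$ and $R'(I_\alpha X,I_\alpha Y)=R'(X,Y)$.

Let $X_1,\dots,X_{4k}$ be an orthonormal basis of a quaternionic subspace. Then
\begin{equation}\label{eq_trace}
\sum_i R(X_i,I_\alpha X_i)=8k\,I_\alpha\qquad(\alpha=1,2,3).
\end{equation}
Indeed, the contribution of $R'$ changes sign when $X_i$ is replaced by $I_\beta X_i$ with $I_\beta I_\alpha=-I_\alpha I_\beta$. Next, if $Y$ is orthogonal to the quaternionic line $\HH X$, then
\begin{equation}\label{eq_bisec}
\sum_{\alpha=0}^3\langle R(X,I_\alpha Y)X,I_\alpha Y\rangle=4|X|^2|Y|^2 .
\end{equation}
Here $W$ contributes nothing, since $\sum I_\alpha Y\otimes I_\alpha Y$ lies in $\Lambda^2E\otimes\Lambda^2H$.

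Finally, apply the second Bianchi identity to $e_0\otimes h$, $e_1\otimes h$ and $e_2\otimes h'$. It shows that $(\nabla_{e_0\otimes h}\psi)(e_1,\dots,e_4)$ is symmetric in $e_0,e_1$. Hence $\nabla R$ is given by a quintic form
\begin{equation}\label{eq_quintic}
\tau\in S^5E^*\otimes H^* .
\end{equation}

\subsection{A Bochner formula}
Let $\Sigma$ be a quaternionic submanifold of dimension $4k$. It is totally geodesic \cite{Gray}, so along $\Sigma$ the Levi-Civita connection reduces, locally, to $Sp(k)\times Sp(n-k)\times Sp(1)$. Let $\cV$ be an associated bundle, and let $\rho$ be the action of the Lie algebra $Q$ on it.

A vector has \emph{type $r$} if $\sum_{\alpha=1}^3\rho(I_\alpha)^2$ acts on it by $-r(r+2)$, as it does on $S^rH$. The decomposition into types is parallel. If $u$ has type $r$, then $\nabla u$ has components of types $r\pm1$ only. The following formula is standard for $\Sigma=M$, compare \cite{SW}.

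\begin{lemma}\label{lem_bochner}
Let $u$ be a local section of $\cV$ of type $r$ such that $\nabla u$ has no component of type $r+1$. Then $\Delta u=4kr\,u$. If $r=0$, then $\nabla u=0$.
\end{lemma}

\begin{proof}
For $r=0$ all of $\nabla u$ has type $1$, so it vanishes. Let $r>0$. On the type $r-1$ part of $T^*\Sigma\otimes S^rH$ the operator $\sum I_\alpha\otimes\rho(I_\alpha)$ acts by
\[
\tfrac12\bigl(3+r(r+2)-(r-1)(r+1)\bigr)=r+2 .
\]
Thus $(r+2)\nabla_Xu=-\sum_\alpha\rho(I_\alpha)\nabla_{I_\alpha X}u$. Take the divergence and use \eqref{eq_trace}:
\[
(r+2)\Delta u=-\tfrac12\sum_{\alpha,i}\rho(I_\alpha)R(X_i,I_\alpha X_i)u
=-4k\sum_\alpha\rho(I_\alpha)^2u=4kr(r+2)u.\qedhere
\]
\end{proof}

\section{Families of quaternionic submanifolds}\label{sec_fam}

\subsection{Leaves and strata}
Fix $1\le k\le n$. Let $\cG\to M$ be the compact bundle of quaternionic subspaces of real dimension $4k$. For $p=(x,P)\in\cG$ put $N=P^\perp$. The connection gives
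\[
T_p\cG=P\oplus N\oplus\Hom_\HH(P,N),
\]
and we use the metric for which this sum is orthogonal. The first summands form an analytic distribution $\cD$. Its integral manifolds of dimension $4k$ are exactly the Gauss lifts of the quaternionic submanifolds of that dimension. We call the maximal connected ones \emph{leaves}, and denote their union by $A$.

By Nagano's theorem \cite{Nag}, $p\in A$ if and only if all iterated brackets of a local analytic frame of $\cD$ take values in $\cD_p$ at $p$. The common zero set of any family of analytic functions is analytic \cite{WB}. So $A$ is a compact analytic subset of $\cG$.

\begin{lemma}\label{lem_curves}
A Lipschitz curve which is tangent to $\cD$ almost everywhere and meets $A$ lies in a single leaf.
\end{lemma}

\begin{proof}
Near a point of $A$ choose coordinates $(\xi,\eta)$ in which $\{\eta=0\}$ is a piece of its leaf. Then $\cD$ is given by $d\eta=G(\xi,\eta)\,d\xi$ with $G(\xi,0)=0$. Along the curve $|\eta'|\le C|\eta|$, so the curve stays in the leaf for nearby times, in both directions. Since $A$ is closed, the claim follows by connectedness.
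\end{proof}

\begin{lemma}\label{lem_strata}
The set $A$ is a finite disjoint union of connected analytic submanifolds $B\subset\cG$, called \emph{strata}. Each stratum is a union of leaves and has finite volume. A stratum of dimension $4k$ is a compact leaf.
\end{lemma}

\begin{proof}
We use the following facts on a nonempty subanalytic subset $C$ of a compact analytic manifold \cite{BM,YC}.
\begin{itemize}
\item $C$ has finitely many connected components and finite volume in its own dimension, and $\dim(\overline C\setminus C)<\dim C$.
\item The set $C^\circ$ of points near which $C$ is an analytic submanifold of dimension $\dim C$ is subanalytic, and $\dim(C\setminus C^\circ)<\dim C$.
\end{itemize}
Consider the local flows of analytic sections of $\cD$. They are analytic diffeomorphisms between open subsets of $\cG$. They preserve each leaf and act on it locally transitively. Hence, if $C\subset A$ is a union of leaves, so are $C^\circ$ and $\overline C$.

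Take the components of $A^\circ$ as strata, and continue by induction with the closed set $A\setminus A^\circ$. If $\dim B=4k$, then $B$ is a leaf. In that case $\overline B\setminus B$ is a union of leaves and has dimension less than $4k$, so it is empty.
\end{proof}

\subsection{Jacobi fields}
Until the end of Section~\ref{sec_sym} we fix a stratum $B$ of dimension $4k+d$ with $d>0$. It is foliated by leaves, and the normal bundle of the foliation is a subbundle
\[
\cJ=TB/\cD\ \subset\ N\oplus\Hom_\HH(P,N)
\]
of rank $d$. The symbols $\nabla$ and $\Delta$, applied to sections over $B$, refer to the Levi-Civita connection along the leaves.

In a foliation chart with transverse coordinates $t_1,\dots,t_d$, let $v_j$ be the class of $\partial/\partial t_j$ in $\cJ$. Each $v_j=(s,\varphi)$ is the velocity of a family of Gauss lifts. Thus $s$ is the normal variation field of a family of totally geodesic submanifolds, and $\varphi=\nabla s$. Linearizing the vanishing of the second fundamental form gives the Jacobi equation, so that
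\begin{equation}\label{eq_jacobi}
\nabla_Xs=\varphi(X),\qquad \nabla_X\varphi=R(X,s)|_P\qquad(X\in P).
\end{equation}
Note that $R(X,s)$ commutes with $Q$. It maps $P$ to $N$ because $R(P,P)P\subset P$. We abbreviate \eqref{eq_jacobi} as $\nabla_Xv=\Theta_Xv$. The tensor $\Theta$ is $Sp(1)$-invariant, and both $\Theta$ and $\nabla\Theta$ are bounded on $B$.

\begin{prop}\label{prop_split}
We have $\cJ=N'\oplus\fa$, where $N'\subset N$ is a quaternionic subbundle and $\fa\subset\Hom_\HH(P,N)$. Both summands are parallel along the leaves. For $X\in P$, $s\in N'$ and $\varphi\in\fa$ we have
\begin{equation}\label{eq_closed}
\varphi(X)\in N',\qquad R(X,s)|_P\in\fa .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1, in which we obtain a twistor equation.}
Consider the Wronskian $u=v_1\wedge\dots\wedge v_d$. It vanishes nowhere, and a change of chart multiplies it by a function which is locally constant on leaves. Letting $\Theta_X$ act as a derivation, we have $\nabla u=\Theta u$. Hence $|\nabla u|\le C|u|$ and $|\Delta u|\le C|u|$, with one constant $C$ on all of $B$.

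Let $r$ be the largest type for which the component $u_r$ of $u$ is not identically zero on $B$. As $\Theta$ is $Sp(1)$-invariant, $\nabla u$ has no components of type larger than $r$. Its component of type $r+1$ equals that of $\nabla u_r$. Lemma~\ref{lem_bochner} therefore gives $\Delta u_r=4kr\,u_r$.

\emph{Step 2, in which we show that $r=0$.}
For $0<\varepsilon\le1$ put $f=(|u_r|^2+\varepsilon^2|u|^2)^{1/2}$. This is the norm of the nowhere vanishing section $(u_r,\varepsilon u)$, and $\varepsilon|u|\le f\le2|u|$. By Kato's inequality,
\[
\Delta f\ \ge\ \frac{4kr|u_r|^2+\varepsilon^2\langle\Delta u,u\rangle}{f}\ \ge\ 2kr\frac{|u_r|^2}{|u|}-C\varepsilon|u| .
\]
Let $\xi=|u|^{-1}\operatorname{grad}f$, with the gradient taken along the leaves. This vector field does not depend on the chart, and it is bounded on $B$. By Lemma~\ref{lem_curves} an integral curve of $\xi$ cannot leave $B$ in finite time, so $\xi$ is complete. In a chart the volume element of $B$ is $|u|\,d\mathrm{vol}_{\mathrm{leaf}}\,dt_1\cdots dt_d$. Hence
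\begin{equation}\label{eq_div}
\Div_B\xi=\frac{\Delta f}{|u|}\ \ge\ 2kr\frac{|u_r|^2}{|u|^2}-C\varepsilon .
\end{equation}
Let $j_t$ be the Jacobian of the flow of $\xi$ at time $t>0$. Since $B$ has finite volume, $\int_B(j_t-1)/t=0$. By \eqref{eq_div} the integrand is at least $-C\varepsilon$, so Fatou's lemma gives $\int_B\Div_B\xi\le0$. Therefore
\[
2kr\int_B\frac{|u_r|^2}{|u|^2}\le C\varepsilon\operatorname{vol}(B).
\]
Letting $\varepsilon\to0$ we get $r=0$.

\emph{Step 3, in which we conclude.}
Now $u$ is fixed by $Sp(1)$, so each fibre of $\cJ$ is an $Sp(1)$-submodule. As $N$ has type $1$ and $\Hom_\HH(P,N)$ has type $0$, we obtain the splitting. By Lemma~\ref{lem_bochner} we have $\nabla u=0$. Thus $\cJ$ and its two summands are parallel. Finally $\Theta_Xv_j=\nabla_Xv_j\in\cJ$, which is \eqref{eq_closed}.
\end{proof}

\section{Submanifolds swept out by a family}\label{sec_sym}

Put $P'=P\oplus N'$. We have $N'\ne0$, for otherwise \eqref{eq_closed} would give $\fa=0$ and $d=0$. We will show that $P'$ is tangent to a locally symmetric quaternionic submanifold.

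\begin{lemma}\label{lem_span}
For every nonzero $X\in P$, the quaternionic span of $\{\varphi(X):\varphi\in\fa\}$ is $N'$.
\end{lemma}

\begin{proof}
Let $s\in N'$ be orthogonal to this span. Then so is each $I_\alpha s$. By \eqref{eq_closed} the vectors $R(X,I_\alpha s)X$ belong to the span. Hence \eqref{eq_bisec} gives $4|X|^2|s|^2=0$.
\end{proof}

\begin{lemma}\label{lem_triple}
At each point of $B$, the quintic \eqref{eq_quintic} vanishes whenever three of its arguments lie in $E_P$ and a fourth lies in $E_{P'}$.
\end{lemma}

\begin{proof}
Differentiate \eqref{eq_jacobi} and skew-symmetrize. For $(s,\varphi)\in\cJ$ and $X,Y\in P$ we obtain an equality of maps defined on $P$:
\[
[R(X,Y),\varphi]=(\nabla_XR)(Y,s)-(\nabla_YR)(X,s)+R(Y,\varphi X)-R(X,\varphi Y).
\]
By Proposition~\ref{prop_split} we may choose $s$ and $\varphi$ independently.

Take $\varphi=0$. The second Bianchi identity gives $(\nabla_sR)(X,Y)|_P=0$, that is,
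\begin{equation}\label{eq_mixed}
\tau(E_P,E_P,E_P,E_{N'},E)=0 .
\end{equation}
Next take $s=0$, and differentiate the resulting identity in a direction $X'\in P$. This is allowed because $\fa$ is parallel. Evaluating on $Y'\in P$ we get
\begin{multline*}
(\nabla_{X'}R)(X,Y)\varphi Y'-\varphi\bigl((\nabla_{X'}R)(X,Y)Y'\bigr)\\
=(\nabla_{X'}R)(Y,\varphi X)Y'-(\nabla_{X'}R)(X,\varphi Y)Y'.
\end{multline*}
All terms except the second vanish, by \eqref{eq_mixed} and the symmetry of $\tau$. So the vector $(\nabla_{X'}R)(X,Y)Y'\in P$ is killed by every $\varphi\in\fa$. It is zero by Lemma~\ref{lem_span}. Hence $\tau(E_P,E_P,E_P,E_P,E)=0$.
\end{proof}

\begin{prop}\label{prop_hull}
For every $p=(x,P)\in B$, the subspace $P'\supsetneq P$ is tangent to a quaternionic submanifold, and the leaf through $(x,P')$ is locally symmetric.
\end{prop}

\begin{proof}
The differential of the projection $B\to M$ has image $P'$ and kernel $\fa$, so its rank is constant. A small neighbourhood of $p$ is therefore mapped submersively onto a submanifold $S$, whose tangent spaces are the spaces $P'$. Thus $S$ is quaternionic, hence totally geodesic. The fibre through $p$ is an analytic family $\Phi$ of subspaces of $P'=T_xS$, with tangent space $\fa$ at $P$.

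Let $P_1,P_2\in\Phi$ and $e_i\in E_{P_i}$. When $\tau(e_1+e_2,\dots,e_1+e_2)$ is expanded, every term contains either $e_1$ or $e_2$ at least three times. So it vanishes by Lemma~\ref{lem_triple}. In other words, the polynomial $\tau$ vanishes on the image of the real analytic map
\[
(P_1,e_1,P_2,e_2)\longmapsto e_1+e_2\in E_{P'} .
\]
Take $P_1=P_2=P$, and let $e_1,e_2$ be a basis of $E_{\HH X}$ for some nonzero $X\in P$. At this point the image of the differential is $E_P+\fa e_1+\fa e_2$. By Lemma~\ref{lem_span} it spans $E_{P'}$ over $\CC$. So the complexification of the map is a submersion there, and $\tau$ vanishes identically on $E_{P'}$.

This argument applies at every point of $S$, so $S$ is locally symmetric. By analyticity the same holds for the whole leaf.
\end{proof}

\section{Wronskians on the twistor space}\label{sec_sec}

In this section $n\ge1$. Let $\widetilde Z$ be the twistor space of the universal cover $\widetilde M$. We fix $m\ge1$ and assume that $V=H^0(\widetilde Z,L^m)$ is nonzero.

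We use the following facts from \cite[\S\S4, 6]{Sal}. The distribution $F$ is the horizontal distribution of the Levi-Civita connection. Locally over $M$ we have $F\simeq\pi^*E\otimes L^{1/2}$ holomorphically. A twistor line $\ell$ has $L\cdot\ell=2$ and normal bundle $\mathcal O(1)^{2n}$. Let $U$ be a bundle associated with a representation of $Sp(n)$. For $r<0$ the bundle $\pi^*U\otimes L^{r/2}$ has no nonzero sections near a twistor line. For $r\ge0$ its holomorphic sections correspond, by restriction to the twistor lines, to the sections of $U\otimes S^rH$ which satisfy the hypothesis of Lemma~\ref{lem_bochner}.

\subsection{Initial forms}
Suppose that a nonzero $s\in V$ vanishes to order exactly $a$ along $\ell$. Its leading term is a nonzero element of
\begin{equation}\label{eq_symbol}
S^aE^*\otimes H^0(\ell,\mathcal O(2m-a)).
\end{equation}
Hence $s$ vanishes to order at most $2m$ at every point. In particular $d=\dim V$ is finite.

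Near $z\in\widetilde Z$, Darboux coordinates $(e,t)$ identify the contact manifold with the Heisenberg group in exponential coordinates. Give the $2n$ coordinates $e$ weight $1$, and give $t$ weight $2$. A section has weighted order at least $i$ at $z$ if and only if all its derivatives along fewer than $i$ vector fields from $F$ vanish at $z$. So the filtration by weighted order is intrinsic. A change of Darboux coordinates acts on initial forms through a graded automorphism of the group, which is linear in $(e,t)$. Thus the bundle $J^q$ of ordinary $q$-jets of $L^m$ has a holomorphic filtration with associated graded bundle
\[
\bigoplus_{a+l\le q}S^aF^*\otimes L^{m-l}=\bigoplus_{a+l\le q}\pi^*S^aE^*\otimes L^{m-(a+2l)/2}.
\]
We write $S^aE^*t^l$ for the summand with indices $(a,l)$. It has weight $a+2l$.

Let $\cU_z$ be the $d$-dimensional span of the weighted initial forms at $z$ of the elements of $V$.

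\begin{lemma}\label{lem_wronskian}
For every $z$, the space $\cU_z$ is invariant under the restricted holonomy group of $E$. The weights of a homogeneous basis of $\cU_z$ do not depend on $z$, and they add up to $2md$. The projection of $\cU_z$ to $\bigoplus_{a+l\le2m}S^aE^*t^l$ is injective.
\end{lemma}

\begin{proof}
For $q\ge2m$, the $q$-jets of a basis of $V$ define a nonzero section of $\Lambda^dJ^q$. Let $w$ be the largest weight such that this section lies in the $w$-th step of the induced filtration everywhere. Its class in the graded piece is a nonzero holomorphic section $\cW=\cW_q$ of a bundle $\pi^*U\otimes L^{r/2}$, where $r=2md-w$. In particular $r\ge0$.

We claim that $r=0$. The group $\pi_1(M)$ multiplies $\cW$ by the character $\det V$. By Hodge theory there is a harmonic function $h$ on $\widetilde M$ such that $\log|\cW|-\pi^*h$ descends to the compact manifold $Z$. It attains its maximum at some point $z_0$, and $\cW(z_0)\neq0$.

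Differentiate along the horizontal lifts through $z_0$ of $4n$ orthogonal unit speed geodesics. Denote the first derivatives by $\nabla_i$, and the sum of the second derivatives by $\Delta_F$. Lemma~\ref{lem_bochner} gives $\Delta_F\cW=4nr\,\cW$. Since $\nabla\cW$ is complex linear on $F$,
\[
2\sum_i\bigl(\operatorname{Re}\langle\nabla_i\cW,\cW\rangle\bigr)^2=\sum_i|\langle\nabla_i\cW,\cW\rangle|^2\le|\cW|^2\sum_i|\nabla_i\cW|^2 .
\]
It follows that $\Delta_F\log|\cW|\ge4nr$. Also $\Delta_F\pi^*h=0$. At a maximum this forces $r=0$.

So $w=2md$, and $\cW_q$ is the pull-back of a parallel section of $U$. In particular it vanishes nowhere. Nonzero elements of $V$ have weighted order at most $4m$, so $\cW_{4m}(z)$ is the Pl\"ucker vector of $\cU_z$. This proves the assertions on holonomy and on weights. Finally, $w$ is the same for $q=4m$ and $q=2m$. Hence $\cW_{4m}(z)$ projects to $\cW_{2m}(z)\ne0$, which is the last assertion.
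\end{proof}

\subsection{The case of full holonomy}

\begin{lemma}\label{lem_max}
If the restricted holonomy group of $E$ is $Sp(n)$, then $V\to J^{2m}_z$ is an isomorphism for every $z$.
\end{lemma}

\begin{proof}
In each weight the $Sp(n)$-modules $S^aE^*t^l$ are irreducible and pairwise nonisomorphic. By Lemma~\ref{lem_wronskian},
\[
\cU_z=\bigoplus_{(a,l)\in\Lambda}S^aE^*t^l
\]
for a nonempty set $\Lambda$ of pairs with $a+l\le2m$.

The subspaces $V^i_z\subset V$ of sections of weighted order at least $i$ at $z$ have constant dimension, so they form a vector bundle. Let $z(\lambda)$ be an integral curve of a vector field $X$ from $F$. Extend a given $s\in V^i_{z(0)}$ to a family $s_\lambda\in V^i_{z(\lambda)}$, with derivative $\dot s$ at $\lambda=0$. If $D$ is a product of fewer than $i$ vector fields from $F$, then $(Ds_\lambda)(z(\lambda))=0$. Differentiating, we get $D\dot s=-XDs$ at $z(0)$.

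Thus $\dot s\in V^{i-1}_{z(0)}$. Its part of weight $i-1$ is, up to sign, the derivative of the weight $i$ part of $s$ along the right invariant vector field of the Heisenberg group determined by $X$. These vector fields have the form $\partial_X+c\,\omega(X,e)\partial_t$, where $c\ne0$ and $\omega$ is the Levi form. They therefore preserve $\cU_z$.

Consequently, if $(a,l)\in\Lambda$, then $(a-1,l)$, $(a+1,l-1)$ and hence $(a,l-1)$ are in $\Lambda$, whenever their entries are nonnegative. For each $a$ which occurs, $l$ thus runs through an interval $0,\dots,l_a$ with $l_a\le2m-a$. Since the weights add up to $2md$,
\[
0=\sum_{(a,l)\in\Lambda}(2m-a-2l)\dim S^aE=\sum_a(l_a+1)(2m-a-l_a)\dim S^aE .
\]
So $l_a=2m-a$ whenever $a$ occurs. The value $a=0$ occurs, so $(0,2m)\in\Lambda$. Then every $a\le2m$ occurs. Hence $d$ equals the rank of $J^{2m}$, and the injective map $V\to J_z^{2m}$ is bijective.
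\end{proof}

\begin{prop}\label{prop_flat}
If the restricted holonomy group of $E$ is $Sp(n)$, then $W=0$.
\end{prop}

\begin{proof}
Filter the ring $\mathcal R=\bigoplus_{j\ge0}H^0(\widetilde Z,L^{jm})$ by the order of vanishing along a twistor line. By \eqref{eq_symbol}, the associated graded ring embeds in the Veronese ring $\bigoplus_jS^{2jm}\CC^{2n+2}$. By Lemma~\ref{lem_max} the embedding is onto for $j=1$, hence for all $j$.

The Rees algebra now gives a flat projective family over $\mathbb A^1$, with central fibre $(\PP^{2n+1},\mathcal O(2m))$ and all other fibres equal to $\Proj\mathcal R$. Projective space is rigid under small deformations. Hence $\Proj\mathcal R\simeq\PP^{2n+1}$, polarized by $\mathcal O(2m)$.

Since $V$ generates the $1$-jets, it defines a local biholomorphism $\widetilde Z\to\PP^{2n+1}$. The pull-back of $\mathcal O(2)$ differs from $L$ by a torsion line bundle, which is trivial because $\widetilde Z$ is simply connected. Therefore
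\[
h^0(\widetilde Z,L)\ge(n+1)(2n+3)=4n+\dim Sp(n)+3 .
\]
The space $H^0(\widetilde Z,L)$ is the complexification of the Lie algebra of Killing fields of $\widetilde M$ \cite[\S6]{Sal}. So the isotropy algebra at each point is all of $\mathfrak{sp}(n)\oplus\mathfrak{sp}(1)$. It annihilates $\psi\in S^4E^*$, which forces $\psi=0$.
\end{proof}

\section{Proofs of the theorems and final remarks}\label{sec_proofs}

\subsection{Finiteness and closures}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $\cS$ consist of the strata of dimension $4k$ from Lemma~\ref{lem_strata}, for all $1\le k\le n$. This is a finite set of compact leaves, and it contains $M$.

Let $\Sigma$ be a quaternionic submanifold and $P=T_x\Sigma$. If the stratum of $(x,P)$ is in $\cS$, then $\Sigma$ is an open part of it. Otherwise Proposition~\ref{prop_hull} gives a subspace $P'\supsetneq P$ whose leaf is locally symmetric. Repeat the argument with $P'$. The dimension grows at each step, so we reach a subspace $P''\supset P$ whose leaf is locally symmetric and belongs to $\cS$. This leaf is complete, and both it and $\Sigma$ are totally geodesic. Hence it contains $\Sigma$.
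\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_closure}]
If $\Sigma$ is an open part of a member of $\cS$, then by completeness it covers that member, and we are done. So by Theorem~\ref{thm_main} we may assume that the ambient manifold is locally symmetric. After a finite cover it is $\Gamma\backslash G/K$, with $G$ connected and with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. We choose the base point $o$ on a lift of $\Sigma$.

Let $\mathfrak q\subset\mathfrak p$ be the tangent space of this lift. The lift is the orbit $G_1o$ of the connected group with Lie algebra $[\mathfrak q,\mathfrak q]\oplus\mathfrak q$. Since $\Sigma$ has negative Ricci curvature, $G_1$ is semisimple without compact factors. So it is generated by unipotent one-parameter subgroups. By \eqref{eq_trace} it contains $Sp(1)$.

Ratner's theorem \cite{Rat} says that the closure of $\Gamma G_1$ in $\Gamma\backslash G$ is a closed orbit $\Gamma G_2$, for a closed connected subgroup $G_2\supset G_1$. The element $-1\in Sp(1)$ lies in $G_2$ and induces the Cartan involution. Hence $\mathfrak g_2=(\mathfrak g_2\cap\mathfrak k)\oplus(\mathfrak g_2\cap\mathfrak p)$, and the second summand is $Sp(1)$-invariant. Thus $G_2o$ is a totally geodesic quaternionic submanifold. Its quotient by $\Gamma\cap G_2$ is compact and locally symmetric, and maps onto the closure of $\Sigma$.
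\end{proof}

\subsection{Local sections and quotients}

\begin{proof}[Proof of Theorem~\ref{thm_sections}]
The section is a local solution of the twistor equation on $S^{2m}H$. By \cite{BCEG}, the solutions of this equation are the parallel sections of a connection on an auxiliary bundle. The connection is built from the metric, so it is analytic. A local parallel section of an analytic connection extends to the universal cover, compare \cite{Nom}. Hence $H^0(\widetilde Z,L^m)\ne0$.

Suppose that $M$ is not locally symmetric. Then the restricted holonomy group of $E$ is $Sp(n)$. For $n\ge2$ this follows from Berger's classification, as $M$ is locally irreducible and not Ricci flat \cite[Ch.~10, 14]{Besse}. For $n=1$, a smaller group would make $M$ locally K\"ahler for the opposite orientation. Then $W$ would be determined by the K\"ahler form and the constant scalar curvature, hence parallel.

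Proposition~\ref{prop_flat} now gives $R=R_0$. So $M$ is locally symmetric, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_nogo}]
Suppose that $\Sigma$ is a quaternionic submanifold of a compact quaternion-K\"ahler manifold, which is then negative too. By Theorem~\ref{thm_main}, $\Sigma$ is an open part of a compact negative manifold which is not locally symmetric. By Theorem~\ref{thm_sections}, it remains to find a nonzero section of some $L^m$, $m\ge1$, on the twistor space of $\Sigma$. A Killing field gives a section of $L$.

Now let $\Sigma$ be open in a quotient by a compact group $K$. By \cite{Swann}, its Swann bundle is, up to $\pm1$, open in the hyperk\"ahler quotient of a flat space $\HH^{p,q}$ by $K$. Sections of $L^m$ are the holomorphic functions of degree $2m$ on this bundle. Let $Y$ be the germ of the zero set of the complex moment map at a point over $\Sigma$. It is smooth, and its local quotient by $K_\CC$ is the Swann bundle. In particular the complex symplectic form is nonzero on $Y$.

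Assume that all homogeneous $K_\CC$-invariant polynomials of positive degree vanish on $Y$. By the Hilbert--Mumford criterion, $Y$ is covered by the $K_\CC$-translates of finitely many subspaces, on each of which some one-parameter subgroup has only positive weights. These subspaces are isotropic. The $K_\CC$-orbits are null directions of the zero set of the moment map. So $Y$ is isotropic, a contradiction. Thus some homogeneous invariant of positive degree is nonzero on $Y$, and its square is the required section.
\end{proof}

\begin{rem}
Theorem~\ref{thm_main} fails for zero scalar curvature, as the fibres of a product of two K3 surfaces show. For positive scalar curvature it follows from the LeBrun--Salamon conjecture.
\end{rem}

\begin{rem}
To prove that every compact negative quaternion-K\"ahler manifold is locally symmetric, it would now suffice to produce one local section of a positive power of $L$, or a proper quaternionic germ through each point of some open set. We do not know how to obtain either from compactness alone.
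\end{rem}

\begin{thebibliography}{99}

\bibitem{BFMS} U.~Bader, D.~Fisher, N.~Miller, M.~Stover, Arithmeticity, superrigidity, and totally geodesic submanifolds, \emph{Ann. of Math.} 193 (2021).

\bibitem{Besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BM} E.~Bierstone, P.~Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988).

\bibitem{BCEG} T.~Branson, A.~\v Cap, M.~Eastwood, A.~R. Gover, Prolongations of geometric overdetermined systems, \emph{Internat. J. Math.} 17 (2006).

\bibitem{BW} J.~Buczy\'nski, J.~A. Wi\'sniewski, Algebraic torus actions on contact manifolds, with an appendix by A.~Weber, arXiv:1802.05002.

\bibitem{Cor} K.~Corlette, Archimedean superrigidity and hyperbolic geometry, \emph{Ann. of Math.} 135 (1992).

\bibitem{FFL} S.~Filip, D.~Fisher, B.~Lowe, Finiteness of totally geodesic hypersurfaces, preprint, 2024.

\bibitem{Fu} B.~Fu, The classification of Fano contact manifolds revisited, arXiv:2611.01423.

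\bibitem{GL} K.~Galicki, H.~B. Lawson, Quaternionic reduction and quaternionic orbifolds, \emph{Math. Ann.} 282 (1988).

\bibitem{Gray} A.~Gray, A note on manifolds whose holonomy group is a subgroup of $Sp(n)\cdot Sp(1)$, \emph{Michigan Math. J.} 16 (1969).

\bibitem{GS} M.~Gromov, R.~Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992).

\bibitem{HLW} Z.~Hu, K.~Liu, X.~Wan, Transverse rational curves and the LeBrun--Salamon conjecture, arXiv:2610.10410.

\bibitem{LeB} C.~LeBrun, On complete quaternionic-K\"ahler manifolds, \emph{Duke Math. J.} 63 (1991).

\bibitem{Mar} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MM} G.~Margulis, A.~Mohammadi, Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces, \emph{Ergodic Theory Dynam. Systems} 42 (2022).

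\bibitem{Nag} T.~Nagano, Linear differential systems with singularities and an application to transitive Lie algebras, \emph{J. Math. Soc. Japan} 18 (1966).

\bibitem{Nom} K.~Nomizu, On local and global existence of Killing vector fields, \emph{Ann. of Math.} 72 (1960).

\bibitem{OAI} OpenAI, Contact Fano manifolds and the LeBrun--Salamon conjecture, preprint, 2026, github.com/openai/math.

\bibitem{Rat} M.~Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, \emph{Duke Math. J.} 63 (1991).

\bibitem{Sal} S.~Salamon, Quaternionic K\"ahler manifolds, \emph{Invent. Math.} 67 (1982).

\bibitem{SW} U.~Semmelmann, G.~Weingart, Vanishing theorems for quaternionic K\"ahler manifolds, \emph{J. Reine Angew. Math.} 544 (2002).

\bibitem{Shah} N.~A. Shah, Closures of totally geodesic immersions in manifolds of constant negative curvature, in \emph{Group theory from a geometrical viewpoint}, World Scientific, 1991.

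\bibitem{Swann} A.~Swann, HyperK\"ahler and quaternionic K\"ahler geometry, \emph{Math. Ann.} 289 (1991).

\bibitem{WB} H.~Whitney, F.~Bruhat, Quelques propri\'et\'es fondamentales des ensembles analytiques-r\'eels, \emph{Comment. Math. Helv.} 33 (1959).

\bibitem{YC} Y.~Yomdin, G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}
\end{document}
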